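\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\cS{\mathcal{S}}
\newcommand\cP{\mathcal{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cV{\mathcal{V}}

\begin{document}

\title[Unforced blowup with two components]{Unforced blowup for two-component supercritical defocusing Schr\"odinger systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the systems $i\partial_t u+\Delta u=\nabla F(u)$ for $u\colon \R\times\R^d\to\C^m$, where the smooth potential $F$ is positive, phase invariant, and homogeneous of order $p+1$ outside the unit ball. For each energy-supercritical pair $(d,p)$, Tao found such a system that blows up in finite time, using $O(d^2)$ components and an added forcing term. He conjectured that the forcing is unnecessary. We prove this conjecture, and show that two components suffice, for all $d\ge3$ and all real $p>1+\frac4{d-2}$. The initial data are smooth, radial and compactly supported, and the singularity is modelled on an exact radial self-similar solution. For solutions of this kind the number two is optimal: the scalar equation has none when $p$ is slightly supercritical.

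As in Tao's work, we choose the densities first and the potential last. The densities are small perturbations of an explicit solution of a dispersionless problem.
\end{abstract}

\maketitle

\section{Introduction}

Give $\C^m$ the real inner product $\langle v,w\rangle=\operatorname{Re}\sum_j v_j\overline{w_j}$, and take gradients with respect to it. Fix $p>1$. A \emph{homogeneous potential} is a smooth function $F_0\colon\C^m\setminus\{0\}\to(0,\infty)$ such that $F_0(zv)=|z|^{p+1}F_0(v)$ for all $z\in\C\setminus\{0\}$. An \emph{admissible potential} is a smooth function $F\colon\C^m\to\R$ that is positive away from the origin, satisfies $F(e^{i\theta}v)=F(v)$, and equals a homogeneous potential on $\{|v|\ge1\}$. These are the defocusing potentials of Tao \cite{tao}. We consider the system
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\nabla F(u),\qquad u(t)\colon\R^d\to\C^m .
\end{equation}
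It conserves mass, momentum and a positive energy. The scalar defocusing NLS is the case $m=1$, $F(v)=|v|^{p+1}/(p+1)$. For admissible $F$, Schwartz data give a unique smooth solution that is Schwartz in space and can be continued as long as it stays bounded; see \cite{caz} and \cite[\S1]{tao}.

The scalar equation is globally well-posed in the energy space when $d\le2$ or $p\le1+\frac4{d-2}$; see \cite{caz,ckstt,rv,visan}. This paper concerns the energy-supercritical range
\begin{equation}\label{super}
d\ge3,\qquad p>1+\frac4{d-2}.
\end{equation}
For each such pair, Tao \cite{tao} constructed an admissible potential with $m=O(d^2)$ for which \eqref{nls} blows up once a smooth forcing term is added to the right-hand side. He conjectured that the forcing can be removed.

Blowup has since been proved for the unforced scalar equation at particular exponents. The first examples are due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs}; see \cite{clgss} for non-radial ones. Buck, Carballeira, G\'omez-Serrano and Shi \cite{bcgs} reached dimensions three and four by a computer-assisted construction of self-similar solutions. A preprint of OpenAI \cite{openai} gives stable blowup on $\mathbb T^{12}$. These results are listed in Table \ref{known}. To our knowledge, Tao's theorem has remained the only one that covers all of \eqref{super}. We remove its forcing term and lower its number of components to two.

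\begin{theorem}[Unforced blowup]\label{main}
Assume \eqref{super} and let $m\ge2$. There are an admissible potential $F$, a radial $u_0\in C_c^\infty(\R^d;\C^m)$ and a time $0<T<\infty$ such that the solution of \eqref{nls} with $u(0)=u_0$ is smooth and Schwartz in space on $[0,T)$, and
$$\lim_{t\to T^-}(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}$$
exists and lies in $(0,\infty)$.
\end{theorem}

\begin{table}[ht]
\caption{Blowup results in the defocusing supercritical case.}\label{known}
\begin{tabular}{|l|l|l|l|}
\hline
Source & $(d,p)$ & $m$ & Forcing\\
\hline
\cite{tao} & all of \eqref{super} & $O(d^2)$ & yes\\
\cite{mrrs} & $(5,9),(6,5),(8,3),(9,3)$ & $1$ & no\\
\cite{bcgs} & $(3,27),(4,9),(5,7)$ & $1$ & no\\
\cite{openai} & on $\mathbb T^{12}$, arbitrarily large odd $p$ & $1$ & no\\
Theorem \ref{main} & all of \eqref{super} & $2$ & no\\
\hline
\end{tabular}
\end{table}

The blowup is stable up to finitely many directions (Proposition \ref{local}). It is modelled on an exact solution defined on
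$$H=\big((-\infty,0]\times\R^d\big)\setminus\{(0,0)\}.$$

\begin{theorem}[Self-similar solutions]\label{self}
Assume \eqref{super} and let $m\ge2$. There are a homogeneous potential $F_0$ and a smooth, radial, nowhere vanishing solution $U\colon H\to\C^m$ of \eqref{nls} with $F=F_0$ such that
$$U(\lambda^2t,\lambda x)=\lambda^{-\frac2{p-1}}U(t,x)\qquad\text{for all }\lambda>0.$$
\end{theorem}

The solutions in \cite{tao} are non-radial and are only shown to be discretely self-similar; the continuously self-similar case is left open in \cite[\S3]{tao}.

One would most like to take $m=1$, where there is no potential left to choose. We do not know whether Theorem \ref{main} holds for $m=1$ throughout \eqref{super}. We can show that Theorem \ref{self} does not, even if a rotating phase is allowed, as it is in \cite{bcgs,openai}.

\begin{theorem}[Two components are necessary]\label{scalar}
For each $d\ge3$ there is $\delta_d>0$ with the following property. Let $0<p-1-\frac4{d-2}<\delta_d$ and $\mu\in\R$. If $U\colon H\to\C$ is a smooth radial solution of $i\partial_tU+\Delta U=|U|^{p-1}U$, and $U(\lambda^2t,\lambda x)=\lambda^{-\frac2{p-1}+i\mu}U(t,x)$ for all $\lambda>0$, then $U=0$.
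\end{theorem}

Thus two is the least number of components for which radial self-similar blowup occurs in the whole supercritical range. Theorem \ref{scalar} does not exclude other kinds of scalar blowup.

The proof of Theorem \ref{main} is a chain of reductions. In Section \ref{sec-local} we deduce it from Theorem \ref{self}. Cutting off $U$ in space creates an error, which is the forcing term of \cite{tao}. We cancel this error by adjusting the data in finitely many compactly supported directions. This type of argument is known from \cite{mrrs,li,bcgs}. Our version allows non-polynomial nonlinearities and all real $p$, because the perturbation is made to vanish to high order at the singular point. The linear estimate that it needs is proved in Appendix \ref{app}.

In Sections \ref{sec-pot} and \ref{sec-field} we eliminate the potential and then the field, following the strategy of \cite{tao-nlw,tao}. A radial, continuously self-similar solution traces out only an arc in projective space. The Nash embedding theorem is therefore replaced by the fact that $\mathbf{CP}^1$ contains embedded arcs of every length, and this is why $m=2$ suffices.

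The cost is that the angular stress and the independent energy current, which supply much of the freedom in \cite{tao}, are no longer available. What remains is a system of three linear ODEs for four densities, with positivity constraints. In Section \ref{sec-disp} we show that its dispersive term can be treated as a perturbation, an idea used in a different regime in \cite{mrrs}. In Section \ref{sec-end} we solve the dispersionless system explicitly. Theorem \ref{scalar} is proved in Section \ref{sec-scalar}.

\section{Notation}

We assume \eqref{super} throughout, and set
$$a=\frac2{p-1},\qquad b=2a,\qquad \sigma=d-b,\qquad c=\frac b{b+1},$$
\begin{equation}\label{nu}
\gamma=\frac{(b+2)(d-1)}{b+1},\qquad \nu=\gamma-b-2=\frac{(b+2)(\sigma-2)}{b+1}.
\end{equation}
Supercriticality says that $\sigma>2$, or equivalently that $\nu>0$. Note that $ap=a+2$ and $b(p+1)=2(b+2)$.

We write $X\lesssim Y$ for $|X|\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. We put $\langle v\rangle=(1+|v|^2)^{1/2}$, and $B_R$ is the ball of radius $R$ about the origin. For functions of $r=|x|$, a prime denotes $d/dr$, and $D=r\,d/dr$. Thus $\Delta=r^{-2}D(D+d-2)$.

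For $j\in\{2,4\}$ and $s\in\R$, let $\cS_j^s$ be the space of (possibly vector-valued) functions
$$(1+r^j)^{s/j}f\Big(\frac{r^j}{1+r^j}\Big),\qquad f\in C^\infty([0,1]).$$
Equivalently, $g\in\cS_j^s$ if $g$ is a smooth function of $r^j\in[0,\infty)$ and $r^{-s}g$ is a smooth function of $r^{-j}$ up to $r=\infty$. Let $\cP_j^s$ be the subset for which $f>0$ on $[0,1]$. Both $D-s$ and $\Delta$ map $\cS_2^s$ to $\cS_2^{s-2}$.

\section{Reduction to a self-similar solution}\label{sec-local}

Let $F_0,U$ be as in Theorem \ref{self}. Define an admissible potential by
$$F(v)=\varphi(|v|)F_0(v)+(1-\varphi(|v|))|v|^2,$$
where $\varphi\colon[0,\infty)\to[0,1]$ is smooth, vanishes near $0$, and equals $1$ on $[1,\infty)$. Put
$$\lambda=\lambda(t)=\sqrt{-t},\qquad\rho=(|x|^2+\lambda^2)^{1/2},\qquad\cV=\nabla^2F_0(U).$$
Here $\cV(t,x)$ is a real-linear operator on $\C^m$. Scaling and the compactness of $H\cap\{\rho=1\}$ give
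\begin{equation}\label{symbol}
|U|\sim\rho^{-a},\qquad|\nabla^jU|\lesssim_j\rho^{-a-j},\qquad|\nabla^j\cV|\lesssim_j\rho^{-2-j}.
\end{equation}
Fix $0<r_0<1/4$ such that $|U|\ge1$ when $|x|\le4r_0$ and $\lambda\le r_0$. Fix a radial $\chi\in C_c^\infty(B_{3r_0})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2r_0}$, and an integer $k\ge\frac d2+3$. In this section and in the appendix, implied constants may depend on these choices and on the exponent $\eta$ introduced below.

\begin{proposition}[Localisation]\label{local}
There are $t_0<0$, $\delta>0$ and a finite-dimensional real subspace $E_0\subset C_c^\infty$ with the following property. Whenever $\|w_0\|_{H^k}\le\delta$, there are $e\in E_0$ and a solution $u\in C([t_0,0);H^k)$ of \eqref{nls} with
$$u(t_0)=\chi U(t_0)+w_0+e,\qquad\sup_{t_0\le t<0}\|u(t)-\chi U(t)\|_{H^{k-2}}<\infty .$$
The same holds with all functions restricted to be radial.
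\end{proposition}

Take $w_0=0$ in the radial version. Then $u(t_0)\in C_c^\infty$, so $u$ is smooth and Schwartz in space. Since $u-\chi U$ is bounded, $\lambda^a\|u(t)\|_{L^\infty}\to\|U(-1)\|_{L^\infty}$ as $t\to0$. A translation in time gives Theorem \ref{main}.

We now prove the proposition; the argument is the same in the radial case. We use the norms
$$\|w\|_{X_\lambda}^2=\|\nabla^kw\|_{L^2}^2+\lambda^{-2k}\|w\|_{L^2(B_\lambda)}^2,\qquad\|w\|_\lambda=\|w\|_{X_\lambda}+\|w\|_{L^2}.$$
For $0<\eta<1/2$ and $w\in H^k$ we have the Hardy inequality
\begin{equation}\label{hardy}
\sum_{j=0}^k\big\|\rho^{j-k}(\lambda/\rho)^\eta\nabla^jw\big\|_{L^2}\lesssim\|w\|_{X_\lambda}.
\end{equation}
To see this, rescale to $\lambda=1$ and take $w\in C_c^\infty$. Poincar\'e's inequality controls $\|w\|_{H^k(B_2)}$, so after a cutoff we may assume that $w$ vanishes on $B_1$. Now iterate the inequality $|\frac d2+s|\,\||x|^sf\|_{L^2}\le\||x|^{s+1}\nabla f\|_{L^2}$ with $s=j-k-\eta$, noting that $s\ne-d/2$.

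The function $u=\chi U+w$ solves \eqref{nls} if and only if
\begin{equation}\label{lin}
i\partial_tw+\Delta w=\cV w+g
\end{equation}
holds with
$$g=\cR(w):=\nabla F(\chi U+w)-(i\partial_t+\Delta)(\chi U)-\cV w.$$
The following estimate is proved in Appendix \ref{app}.

\begin{proposition}[Linear estimate]\label{linear}
For all but countably many $\eta\in(0,1/2)$ there is a finite-dimensional real subspace $E\subset C_c^\infty$ with the following property. Let $t_0=-\lambda_0^2$, where $\lambda_0=2^{-n_0}$ and $n_0\in\mathbb N$. Let $w_0\in H^k$ and $g\in C([t_0,0);H^k)$ satisfy
$$\mathcal B:=\lambda_0^\eta\|w_0\|_{\lambda_0}+\sup_t\lambda^{2+\eta}\|g(t)\|_\lambda<\infty.$$
Then there is $e\in E$, depending linearly on $(w_0,g)$, such that the solution of \eqref{lin} with $w(t_0)=w_0+e(\cdot/\lambda_0)$ satisfies $\sup_t\lambda^\eta\|w(t)\|_\lambda\lesssim\mathcal B$, uniformly in $n_0$.
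\end{proposition}

\begin{lemma}[Nonlinear estimate]\label{nonlinear}
There is $N=N(d,p,k)\ge1$, independent of $\eta$, such that for $\lambda\le r_0$ and $w_1,w_2\in H^k$,
$$\|\cR(0)\|_\lambda\lesssim1,\qquad\|\cR(w_1)-\cR(w_2)\|_\lambda\lesssim\Lambda^N\|w_1-w_2\|_\lambda,$$
where $\Lambda=\lambda^{-\eta}(1+\|w_1\|_\lambda+\|w_2\|_\lambda)$.
\end{lemma}

\begin{proof}
The function $\cR(0)$ is supported in $\{2r_0\le|x|\le3r_0\}$ and has bounded derivatives. This gives the first bound.

For the second, we use $|\nabla^jF(v)|\lesssim_j\langle v\rangle^{p+1-j}$. On $\{|x|>r_0\}$ all derivatives of $\chi U$ and $\cV$ are bounded. The usual Moser estimates therefore give the required $H^k$ bound on this region.

Cover $B_{r_0}$ by $\Omega_\lambda=B_\lambda$ and the annuli $\Omega_R=B_R\setminus B_{R/2}$, where $R=2^n\lambda\le2r_0$ and $n\ge1$. On $\Omega_R$ we have $\rho\sim R$ and $\langle U\rangle\sim R^{-a}$. The rescaled $H^k$ norm
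$$[f]_R=\sum_{j\le k}R^{j-d/2}\|\nabla^jf\|_{L^2(\Omega_R)}$$
controls $\|f\|_{L^\infty(\Omega_R)}$ and satisfies $[fg]_R\lesssim[f]_R[g]_R$. By \eqref{hardy},
\begin{equation}\label{vanish}
[w]_R\lesssim R^{k-d/2}\lambda^{-\eta}\|w\|_\lambda .
\end{equation}
On $\Omega_R$ we have $\cR(w)=\nabla F(U+w)-\nabla F(U)-\nabla^2F(U)w$. Hence, with $\bar w=\theta w_1+(1-\theta)w_2$,
$$\cR(w_1)-\cR(w_2)=\int_0^1\!\!\int_0^1\nabla^3F(U+\theta'\bar w)(\bar w,w_1-w_2)\,d\theta'\,d\theta.$$
Put $v=U+\theta'\bar w$. Then $[v]_R\lesssim R^{-a}\Lambda$ and $|v-U|\lesssim\Lambda$. Peetre's inequality $\langle v\rangle^s\lesssim\langle U\rangle^s\langle v-U\rangle^{|s|}$ gives
$$|\nabla^{3+j}F(v)|\lesssim R^{-a(p-2-j)}\Lambda^{|p-2-j|}.$$
By the chain rule and the Gagliardo--Nirenberg inequalities,
$$[\nabla^3F(v)]_R\lesssim\sum_{j\le k}\|\nabla^{3+j}F(v)\|_{L^\infty(\Omega_R)}[v]_R^j\lesssim R^{a-2}\Lambda^{p+2k+2}.$$
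Together with \eqref{vanish}, this shows that
$$R^{d/2-k}[\cR(w_1)-\cR(w_2)]_R\lesssim R^{k-d/2+a-2}\Lambda^{p+2k+4}\|w_1-w_2\|_\lambda.$$
The left side controls the contribution of $\Omega_R$ to the norm $\|\cdot\|_\lambda$. The power of $R$ on the right is positive, so we can sum over $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Fix $\eta\le1/(2N+1)$ for which Proposition \ref{linear} holds. Consider the set of $w\in C([t_0,0);H^k)$ with
$$\|w\|_*:=\sup_t\lambda^\eta\|w(t)\|_\lambda\le1.$$
On this set $\Lambda\le3\lambda^{-2\eta}$, so Lemma \ref{nonlinear} gives
$$\|\cR(w)\|_\lambda\lesssim\lambda^{-1},\qquad\lambda^{2+\eta}\|\cR(w_1)-\cR(w_2)\|_\lambda\lesssim\lambda_0\|w_1-w_2\|_*.$$
Map $w$ to the solution provided by Proposition \ref{linear} with $g=\cR(w)$. If first $\lambda_0$ and then $\delta$ are chosen small, this map is a contraction of the set into itself. Its fixed point gives $u=\chi U+w$, with $E_0=\{e(\cdot/\lambda_0):e\in E\}$.

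Finally, \eqref{symbol} and \eqref{hardy} give $\|\cV w\|_{H^{k-2}}\lesssim\lambda^{-\eta}\|w\|_\lambda$. The equation then yields $\|\partial_tw\|_{H^{k-2}}\lesssim\lambda^{-1}=|t|^{-1/2}$, which is integrable in time.
\end{proof}

It remains to prove Theorem \ref{self}.

\section{Eliminating the potential}\label{sec-pot}

Let $h>0$ be a parameter. For a profile $Q=Q(r)$, put
\begin{equation}\label{ansatz}
U(t,x)=\ell^{-a}Q(|x|/\ell),\qquad\ell=\sqrt{-4t/h}.
\end{equation}
Then $(i\partial_t+\Delta)U=h^{-2}\ell^{-a-2}\cN(|x|/\ell)$, where
$$\cN=h^2\Delta Q+2ih(D+a)Q.$$
If $\cN=\nabla F_1(Q)$ for a homogeneous potential $F_1$, then $\Phi=F_1(Q)$ satisfies
\begin{equation}\label{three}
\langle\cN,Q\rangle=(p+1)\Phi,\qquad\langle\cN,iQ\rangle=0,\qquad\langle\cN,Q'\rangle=\Phi'.
\end{equation}
These relations do not mention $F_1$. Write $\xi=r^2/(1+r^2)$, and let $\pi\colon\C^m\setminus\{0\}\to\mathbf{CP}^{m-1}$ be the projection.

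\begin{theorem}[Second reduction]\label{red2}
There are $h>0$, $\Phi\in\cP_2^{-b-2}$ and a smooth map $q\colon[0,1]\to\C^m\setminus\{0\}$ such that $\pi\circ q$ is an embedding and $Q=(1-\xi)^{a/2}q(\xi)$ satisfies \eqref{three}.
\end{theorem}

We show that this implies Theorem \ref{self}. Since $Q\in\cS_2^{-a}$, we have $\cN\in\cS_2^{-a-2}$. So we may write
$$\cN=(1-\xi)^{a/2+1}q_1(\xi),\qquad\Phi=(1-\xi)^{a+1}\phi(\xi),$$
with $q_1,\phi$ smooth and $\phi>0$ on $[0,1]$. Since $a(p+1)/2=a+1$, the relations \eqref{three} become
\begin{equation}\label{three2}
\langle q_1,q\rangle=(p+1)\phi,\qquad\langle q_1,iq\rangle=0,\qquad\langle q_1,\partial_\xi q\rangle=\partial_\xi\phi.
\end{equation}
By continuity they hold on all of $[0,1]$.

We look for $F_1(v)=|v|^{p+1}f(\pi(v))$ with $\nabla F_1(q)=q_1$. It suffices that, along the curve $q$,
$$f\circ\pi=f_0:=|q|^{-p-1}\phi,\qquad\nabla(f\circ\pi)=|q|^{-p-1}\big(q_1-(p+1)\phi|q|^{-2}q\big).$$
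By \eqref{three2} the last vector is orthogonal to $q$ and $iq$. It therefore defines a covector field $\omega$ along the arc $\pi\circ q$. The third relation in \eqref{three2} says that $\omega$ agrees with $df_0$ on the tangent to the arc.

Near any point of the arc, choose coordinates $y_1,\dots,y_{2m-2}$ in which the arc is a segment of the first axis. Extend $f_0$ and the components $\omega_j$ smoothly past the endpoint of the segment, if there is one. The function $f_0(y_1)+\sum_{j\ge2}\omega_j(y_1)y_j$ has the required value and differential on the arc, and it is positive near the point. Patch these functions together by a partition of unity, using the constant $1$ away from the arc. The result is a smooth $f>0$ on $\mathbf{CP}^{m-1}$ with the required value and differential on the arc.

By homogeneity, $\nabla F_1(Q)=\cN$. Hence \eqref{ansatz} solves \eqref{nls} with the potential $F_0=h^{-2}F_1$. The formula
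$$U=(\ell^2+|x|^2)^{-a/2}\,q\Big(\frac{|x|^2}{\ell^2+|x|^2}\Big)$$
shows that $U$ extends to a smooth nowhere vanishing function on $H$. This gives Theorem \ref{self}.

\section{Eliminating the field}\label{sec-field}

Put $\eps=h^2$, and introduce the densities
\begin{equation}\label{dens}
M=|Q|^2,\qquad J=h\langle Q',iQ\rangle,\qquad K=h^2|Q'|^2.
\end{equation}
Expanding the inner products shows that \eqref{three} is equivalent to the linear system
\begin{align}
\tfrac\eps2\Delta M-K-2rJ&=(p+1)\Phi,\label{euler}\\
J'+\tfrac{d-1}rJ+(D+b)M&=0,\label{mass}\\
\tfrac12K'+\tfrac{d-1}rK+bJ&=\Phi'.\label{mom}
\end{align}
By Cauchy--Schwarz, the densities of any profile have a nonnegative Gram determinant
\begin{equation}\label{gram}
\Gamma=MK-J^2-\tfrac\eps4(M')^2.
\end{equation}
For a scalar profile $\Gamma$ would have to vanish. With two components it may be positive.

\begin{theorem}[Third reduction]\label{red3}
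For some $\eps>0$ there is a smooth solution $(M,J,K,\Phi)$ of \eqref{euler}--\eqref{mom} with
$$M\in\cP_2^{-b},\qquad J\in r\cS_2^{-b-4},\qquad\Phi\in\cP_2^{-b-2},\qquad\Gamma\in r^2\cP_2^{-2b-8}.$$
\end{theorem}

We show that this implies Theorem \ref{red2}. Define $\theta(r)$ and $s(r)$, both vanishing at $r=0$, by
$$\theta'=\frac J{hM}\in r\cS_2^{-4},\qquad s'=\frac{\sqrt\Gamma}{hM}\in r\cP_2^{-4}.$$
Since $\xi'=2r(1+r^2)^{-2}$, both $\theta$ and $s$ are smooth functions of $\xi\in[0,1]$. Moreover, $\xi\mapsto s$ is a diffeomorphism onto a compact interval $[0,s_1]$.

We need a smooth curve $n\colon[0,s_1]\to\C^2\subset\C^m$ such that $\pi\circ n$ is an embedding and
$$|n|=|\dot n|=1,\qquad\langle\dot n,in\rangle=0.$$
For large $L$, consider the spiral
$$\tau\mapsto e^{-iA(\tau)}(\cos\tau,\ e^{iL\tau}\sin\tau),\qquad\dot A=L\sin^2\tau,\qquad\tfrac\pi6\le\tau\le\tfrac\pi3 .$$
It lies on the unit sphere and satisfies the orthogonality condition. Its projection is embedded, because the ratio of the moduli of its coordinates is $\tan\tau$. Its speed is $(1+L^2\sin^2\tau\cos^2\tau)^{1/2}$, so its length exceeds $s_1$ for large $L$. Let $n$ be an initial piece of it, parametrised by arclength.

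Now set $Q=\sqrt M\,e^{i\theta}\,n(s)$. Then $q=(1-\xi)^{-a/2}Q$ is smooth and nowhere zero on $[0,1]$, and $\pi\circ q$ is an embedding. The vectors $n,in,\dot n$ are orthonormal, so
$$h\langle Q',iQ\rangle=hM\theta'=J,\qquad h^2|Q'|^2=\frac{\frac\eps4(M')^2+J^2+\Gamma}M=K.$$
Thus \eqref{dens} holds, and hence so does \eqref{three}. This gives Theorem \ref{red2}.

\section{Eliminating the dispersion}\label{sec-disp}

As in the last section of \cite{tao}, we solve the mass equation \eqref{mass} by writing
\begin{equation}\label{W}
M=(D+d)W,\qquad J=-r(D+b)W .
\end{equation}
We regard \eqref{euler} as the definition of $\Phi$. Multiplying \eqref{mom} by $(p+1)r$ and substituting, we are left with the single equation
\begin{equation}\label{single}
(D+\gamma)K=c\Big(r^2(D+b+4)(D+b)W+\frac\eps4D\Delta(D+d)W\Big).
\end{equation}
A pair $(W,K)$ determines $M,J,\Phi,\Gamma$ through \eqref{W}, \eqref{euler} and \eqref{gram}. These formulae also make sense for $\eps=0$.

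\begin{theorem}[Fourth reduction]\label{red4}
For $\eps=0$, equation \eqref{single} has a solution $W_0\in\cS_4^{-b}$, $K_0\in r^2\cS_4^{-b-8}$ for which
$$M_0\in\cP_4^{-b},\qquad\Phi_0\in r^2\cP_4^{-b-4},\qquad\Gamma_0\in r^2\cP_4^{-2b-8}.$$
\end{theorem}

We show that this implies Theorem \ref{red3} for all small $\eps>0$. One cannot simply keep $W=W_0$ and integrate \eqref{single} from the origin. That would in general introduce a multiple of $r^{-\gamma}$ into $K$ at infinity, and so destroy smoothness at $t=0$. We integrate only near the origin, and for large $r$ we solve \eqref{single} by differentiation.

\emph{The inner solution.} For $0\le r\le3$ put
$$W^{\rm in}=W_0+\eps r^2,\qquad K^{\rm in}(r)=\int_0^1\tau^{\gamma-1}G(\tau r)\,d\tau,$$
where $G$ is the right side of \eqref{single} evaluated at $W^{\rm in}$. This pair solves \eqref{single}, and it equals $(W_0,K_0)$ when $\eps=0$. Since $G/r^2$ is smooth in $(\eps,r^2)$, so is $K^{\rm in}/r^2$.

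\emph{The outer solution.} We have $\frac14D\Delta(D+d)=r^{-2}L(D)$, where $L(X)=\frac14X(X-2)(X+d-2)(X+d)$. Division with remainder gives polynomials $L_1,L_2$ and a constant $c_0$ with
\begin{align*}
(X+b+4)(X+b)&=(X+\gamma+2)L_1(X)+\nu(\nu+4),\\
L(X)&=(X+\gamma-2)L_2(X)+c_0.
\end{align*}
Define
\begin{equation}\label{Z}
Z=c^{-1}K-r^2L_1(D)W-\eps r^{-2}L_2(D)W.
\end{equation}
Since $(D+\gamma)r^{\pm2}=r^{\pm2}(D+\gamma\pm2)$, equation \eqref{single} is equivalent to
\begin{equation}\label{flat}
(D+\gamma)Z=\big(\nu(\nu+4)r^2+\eps c_0r^{-2}\big)W.
\end{equation}
As $\nu>0$, the coefficient of $W$ is positive on $[1,\infty)$ for small $|\eps|$. On this interval, then, \emph{any} smooth $Z$ yields a solution of \eqref{single}: we recover $W$ from \eqref{flat} and $K$ from \eqref{Z}.

Let $Z^{\rm in}$ be the function \eqref{Z} for the inner solution. Let $Z_0$ be the one for $(W_0,K_0)$ with $\eps=0$. On $[1,\infty)$ take
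$$Z=Z_0+\psi\,(Z^{\rm in}-Z_0),$$
where $\psi$ is smooth, equals $1$ on $[1,2]$ and vanishes on $[3,\infty)$. The resulting solution agrees with the inner one on $[1,2]$. We have thus obtained a solution $(W,K)$ of \eqref{single} on $[0,\infty)$. It depends smoothly on $(\eps,r)$, and it equals $(W_0,K_0)$ when $\eps=0$. We check the conditions of Theorem \ref{red3} in two regions.

\emph{The region $r\le3$.} Here $M$, $J/r$, $\Phi$ and $\Gamma/r^2$ are smooth in $(\eps,r^2)$. At $\eps=0$ the three functions
$$M,\qquad\Gamma/r^2,\qquad(\Phi-\Phi(0))/r^2$$
are positive on $[0,3]$, so they remain positive for small $\eps$. Since $M_0$ is a smooth function of $r^4$, we have $\Delta M_0(0)=0$, and hence
$$(p+1)\Phi(0)=\tfrac\eps2\Delta M(0)=\eps^2d(d+2)>0.$$
Therefore $\Phi>0$ on $[0,3]$.

\emph{The region $r\ge3$.} Put $\zeta=r^{-4}$. Here
$$W=\frac{W_0}{1+\frac{\eps c_0}{\nu(\nu+4)}\zeta},\qquad K=K_0+cr^2L_1(D)(W-W_0)+c\eps r^{-2}L_2(D)W.$$
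It follows that $r^bM$, $r^{b+3}J$, $r^{b+2}K$, $r^{b+2}\Phi$ and $r^{2b+2}\Gamma$ are smooth in $(\eps,\zeta)$ up to $\zeta=0$. Call their values at $\zeta=0$ respectively $M_\infty,J_\infty,K_\infty,\Phi_\infty,\Gamma_\infty$. The leading terms of \eqref{euler} and \eqref{mom} give
\begin{align*}
-\tfrac\eps2b(\sigma-2)M_\infty-K_\infty-2J_\infty&=\tfrac{2(b+2)}b\Phi_\infty,\\
(d-2-\tfrac b2)K_\infty+bJ_\infty&=-(b+2)\Phi_\infty.
\end{align*}
Adding $b/2$ times the first equation to the second, we find
$$(\sigma-2)\big(K_\infty-\tfrac\eps4b^2M_\infty\big)=0.$$
Hence $\Gamma_\infty=M_\infty(K_\infty-\frac\eps4b^2M_\infty)=0$ for every $\eps$, and so $r^{2b+6}\Gamma$ is also smooth in $(\eps,\zeta)$. At $\eps=0$ the functions $r^bM$, $r^{b+2}\Phi$ and $r^{2b+6}\Gamma$ are positive for $0\le\zeta\le3^{-4}$. They therefore remain positive for small $\eps$. This gives Theorem \ref{red3}.

\section{Conclusion of the argument}\label{sec-end}

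We prove Theorem \ref{red4}. When $\eps=0$, any smooth function $P$ gives a solution of \eqref{single}, namely
$$W_0=(D+\gamma+2)P,\qquad K_0=cr^2(D+b+4)(D+b)P.$$
We take $P=z^{b/4}$, where $z=1/(1+r^4)$. (This function also appears, in a different role, at the end of \cite{tao}.) We have $(D+4s)z^s=4sz^{s+1}$ for all $s$, and $\gamma+2=b+\nu+4$. With $Y=\nu+(b+4)z$, we obtain
\begin{align*}
W_0&=(\nu+4+bz)P,\\
K_0&=cb(b+4)\,r^2z^2P,\\
J_0&=-b\,rzYP,\\
M_0&=\big(\sigma(\nu+4+bz)+bzY\big)P,\\
(p+1)\Phi_0&=b\,r^2zP\,\big(2\nu+(2-c)(b+4)z\big).
\end{align*}
Since $\nu>0$ and $c<1$, the conditions on $W_0,K_0,M_0,\Phi_0$ hold. Finally,
$$\Gamma_0=M_0K_0-J_0^2=\frac{b^2}{b+1}\,r^2z^2P^2\,\Theta(z),$$
where
$$\Theta(z)=(b+4)\big(\sigma(\nu+4+bz)+bzY\big)-(b+1)Y^2.$$
This is a quadratic polynomial in $z$ with leading coefficient $-(b+4)^2$, so it is concave. Using $(b+1)\nu=(b+2)(\sigma-2)$, we compute
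\begin{align*}
\Theta(0)&=(b+4)\sigma(\nu+4)-(b+2)(\sigma-2)\nu>0,\\
\Theta(1)&=(\nu+b+4)\big((b+4)(\sigma-1)-(b+2)(\sigma-2)\big)>0.
\end{align*}
Hence $\Theta>0$ on $[0,1]$, which is the condition on $\Gamma_0$. This proves Theorem \ref{red4}, and with it Theorems \ref{self} and \ref{main}.

\section{The scalar equation}\label{sec-scalar}

We now prove Theorem \ref{scalar}. The auxiliary letters of Sections \ref{sec-pot}--\ref{sec-end} are reused here. Let $\delta>0$ be small depending on $d$, and suppose that $0<\sigma-2\le\delta$. Then $p$ lies in a compact subset of $(1,\infty)$, and \emph{all implied constants in this section depend only on $d$}. We show that $U\ne0$ forces $\sigma-2\gtrsim1$.

Put $\alpha=a-i\mu$ and $Q(|x|)=U(-\frac14,x)$. Then
\begin{equation}\label{ode}
\Delta Q+2i(D+\alpha)Q=|Q|^{p-1}Q.
\end{equation}
The function $r^\alpha Q(r)=U(-\frac1{4r^2},e_1)$ is smooth in $r^{-2}$ up to $r=\infty$; call its limit $Q_\infty$.

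We use two identities. First, $\tilde Q=e^{ir^2/2}Q$ satisfies $\Delta\tilde Q+(r^2+2\mu-i\sigma)\tilde Q=|Q|^{p-1}\tilde Q$. Integration by parts gives
\begin{equation}\label{id1}
R^{d-1}\big((Q'+iRQ)\overline Q\big)(R)=\int_0^R\big(|\tilde Q'|^2+|Q|^{p+1}-(r^2+2\mu-i\sigma)|Q|^2\big)r^{d-1}\,dr.
\end{equation}
Second, taking the real inner product of \eqref{ode} with $(D+\alpha)Q$ gives the local energy identity
\begin{multline}\label{id2}
(\sigma-2)\int_0^R\Big(|Q'|^2+\frac{2|Q|^{p+1}}{p+1}\Big)r^{d-1}\,dr\\
=R^{d-2}\Big(\frac{2R^2|Q|^{p+1}}{p+1}+|\alpha Q|^2-|(D+\alpha)Q|^2\Big)(R).
\end{multline}

If $Q_\infty=0$, then $Q$ decays like $r^{-a-2}$ and $Q'$ like $r^{-a-3}$. As $\sigma<4$, the left side of \eqref{id1} tends to zero, and its imaginary part shows that $Q=0$. We therefore assume $Q_\infty\ne0$, and set
$$r_*=\big(|\alpha|^2+|Q_\infty|^{p-1}\big)^{1/4}\gtrsim1,\qquad\tau=r_*^2/r^2.$$
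The main point is that the asymptotic behaviour of $Q$ sets in at $r\sim r_*$, uniformly in $\mu$ and $Q_\infty$.

\begin{lemma}\label{uniform}
There is $\delta'>0$, depending only on $d$, such that whenever $\tau\le\delta'$,
$$r^2|Q|^{p-1}\sim|Q_\infty|^{p-1},\qquad|(D+\alpha)Q|\lesssim r_*^2\,\tau\,|Q|.$$
\end{lemma}

\begin{proof}
Where $Q\ne0$, define real functions $\beta,Y,Z,E$ by
$$\frac{DQ}Q=\beta-a+ir^2Y,\qquad Z=\frac{|Q|^{p-1}}{r^2},$$
\begin{equation}\label{E}
E=r^2(Z+Y^2+2Y)-2\mu+a_1r^{-2},\qquad a_1=a(d-2-a).
\end{equation}
The real and imaginary parts of \eqref{ode}, and the definition of $Z$, give
\begin{align*}
D\beta&=r^2E-(\sigma-2+\beta)\beta,\\
DY&=-\sigma Y-2(1+Y)\beta,\\
DZ&=((p-1)\beta-4)Z.
\end{align*}
Differentiating \eqref{E}, we obtain
$$DE=-r^2\Omega\,(\beta+G)-2a_1r^{-2},$$
where
$$\Omega=4(1+Y)^2-(p-1)Z,\qquad G=\frac2\Omega\big(Z+Y^2+(\sigma-2)Y(1+Y)\big).$$
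Smoothness in $r^{-2}$ shows that $r^2\beta$, $r^2Y$ and $r^4E$ are bounded as $r\to\infty$, and that $r^4Z\to|Q_\infty|^{p-1}$. Let $I$ be the largest interval $(R_1,\infty)$ on which $Q\ne0$ and
\begin{equation}\label{boot}
\tau,\ |\beta|,\ |Y|,\ |E|<\delta,\qquad\tfrac12<r^4Z/|Q_\infty|^{p-1}<2.
\end{equation}

On $I$ we have $Z\lesssim\tau^2$. Since $|\mu|\le r_*^2$, equation \eqref{E} then gives $Y\lesssim\tau$. Hence $\Omega\sim1$, $G\lesssim\tau$, $DY\lesssim|\beta|+\tau$ and $DZ\lesssim\tau^2$. As $\partial G/\partial Y\lesssim\delta$, it follows that
$$D\Omega\lesssim\delta,\qquad DG\lesssim\delta|\beta|+\tau .$$
Put $\mathcal H=(E^2+\Omega(\beta+G)^2)^{1/2}$, so that $\beta\lesssim\mathcal H+\tau$. The terms of size $r^2$ cancel in $D(\mathcal H^2)$, which leaves
$$|D(\mathcal H^2)|\lesssim\mathcal H(\delta\mathcal H+\tau).$$
For small $\delta$ this yields $D(r\mathcal H)\ge-Cr\tau$ almost everywhere. Since $r\mathcal H\to0$ at infinity, integration gives $\mathcal H\lesssim\tau$.

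Thus $|\beta|+|Y|+|E|\lesssim\tau$ on $I$. From $D\log(r^4Z)=(p-1)\beta$ we also get $\log(r^4Z/|Q_\infty|^{p-1})\lesssim\tau$. These bounds improve \eqref{boot} when $\tau$ is small. By continuity, $I$ contains $\{\tau\le\delta'\}$ for a suitable $\delta'$. Finally, $(D+\alpha)Q/Q=\beta+i(r^2Y-\mu)$, and \eqref{E} gives
$$2(r^2Y-\mu)=E-r^2(Z+Y^2)-a_1r^{-2}\lesssim r_*^2\tau.\qedhere$$
\end{proof}

Take $R=C_1r_*$, with $C_1$ large depending only on $d$. By Lemma \ref{uniform}, the right side of \eqref{id2} is bounded below by a positive multiple of
$$r_*^4R^{d-2}|Q(R)|^2\sim R^{d+2}|Q(R)|^2>0.$$
The lemma also gives $Q'(R)\lesssim R|Q(R)|$. The imaginary part of \eqref{id1} therefore yields
$$\int_0^R|Q|^2r^{d-1}\,dr\lesssim R^d|Q(R)|^2.$$
The real part, together with $|\mu|\le R^2$ and $|Q'|\le|\tilde Q'|+r|Q|$, then yields
$$\int_0^R\big(|Q'|^2+|Q|^{p+1}\big)r^{d-1}\,dr\lesssim R^{d+2}|Q(R)|^2.$$
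Comparing the two sides of \eqref{id2}, we obtain $\sigma-2\gtrsim1$. This proves Theorem \ref{scalar}.

\appendix
\section{Proof of the linear estimate}\label{app}

We prove Proposition \ref{linear}. Let $X$ be the real Hilbert space obtained by completing $C_c^\infty$ in the norm of $X_1$. By \eqref{hardy} it embeds in $H^k_{\rm loc}$, and it contains $H^k$ as a dense subspace. The rescaling $\Sigma_\lambda w(x)=\lambda^{d/2-k}w(\lambda x)$ satisfies $\|\Sigma_\lambda w\|_X=\|w\|_{X_\lambda}$. The norms of $X_\lambda$ and $X_{\lambda'}$ are uniformly equivalent when $\lambda/\lambda'\in[\frac12,2]$.

\emph{The flow over one scale.} For $-1\le t\le-\frac14$ and $R\ge1$, the bounds \eqref{symbol} and \eqref{hardy} give
\begin{equation}\label{tail}
\|\nabla^k(\cV w)\|_{L^2}\lesssim\sum_{j\le k}\|\langle x\rangle^{j-k-2}\nabla^jw\|_{L^2}\lesssim\|w\|_{H^k(B_R)}+R^{-1}\|w\|_X.
\end{equation}
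Apply the $L^2$ energy estimate to $\nabla^kw$, and integrate \eqref{lin} in time in $L^2(B_1)$. Gronwall's inequality then shows that $H^k$ solutions of \eqref{lin} satisfy
\begin{equation}\label{step}
\sup_{-1\le t\le-1/4}\|w(t)\|_X\lesssim\|w(-1)\|_X+\int_{-1}^{-1/4}\|g\|_X\,dt.
\end{equation}
So the flow with $g=0$ extends to $X$. It defines a bounded real-linear operator
$$A\colon X\to X,\qquad w(-1)\mapsto\Sigma_{1/2}\,w(-\tfrac14).$$

\emph{The essential norm of $A$ is at most one.} Let $f_n\rightharpoonup0$ in $X$ with $\|f_n\|_X\le1$, and let $w_n$ be the solution with $g=0$ and $w_n(-1)=f_n$. For each $t$, the sequence $w_n(t)$ is bounded and weakly null in $X$. It therefore tends to zero in $H^{k-1}_{\rm loc}$.

We use the local smoothing estimate \cite{cs,sjolin,vega}: for $\psi\in C_c^\infty$,
$$\|\psi e^{it\Delta}f\|_{L^2([0,1];H^{1/2})}\lesssim_\psi\|f\|_{L^2}.$$
By Duhamel's formula and \eqref{tail}, it shows that $\nabla^kw_n$ is bounded in $L^2_tH^{1/2}_{\rm loc}$. Interpolation gives $w_n\to0$ in $L^2_tH^k(B_R)$ for every $R$. By \eqref{tail} again, $\nabla^k(\cV w_n)\to0$ in $L^1_tL^2$. Therefore
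$$\|\nabla^kw_n(-\tfrac14)\|_{L^2}\le1+o(1),\qquad\|w_n(-\tfrac14)\|_{L^2(B_{1/2})}\to0,$$
and so $\limsup\|Af_n\|_X\le1$. If $\Pi_n$ are finite-rank orthogonal projections increasing to the identity, it follows that $\limsup\|A(1-\Pi_n)\|\le1$, as claimed.

Consequently, outside the closed unit disc, the spectrum of the complexification of $A$ consists of isolated eigenvalues of finite algebraic multiplicity. For all but countably many $\eta$ it avoids the circle of radius $2^\eta$. Fix such an $\eta$. Let $P_u$ be the Riesz projection for the spectrum outside this circle, and let $P_s=1-P_u$. Then $P_u$ is real and has finite rank, and there are $\eta_1<\eta<\eta_2$ with
\begin{equation}\label{dich}
\|A^nP_s\|\lesssim2^{\eta_1n},\qquad\|A^{-n}P_u\|\lesssim2^{-\eta_2n}\qquad(n\ge0).
\end{equation}
Here $A$ is inverted on $P_uX$. Since $C_c^\infty$ is dense in $X$, some subspace $E\subset C_c^\infty$ is mapped isomorphically onto $P_uX$ by $P_u$.

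\emph{Choice of the correction.} Let $w$ solve \eqref{lin} with $w(t_0)=w_0+\Sigma_{\lambda_0}^{-1}e$, where $e\in E$ is to be chosen. Put $f_n=\Sigma_{2^{-n}}w(-4^{-n})$ for $n\ge n_0$. By the scale invariance of $\cV$ and by \eqref{step},
$$f_{n+1}=Af_n+g_n,\qquad\|g_n\|_X\lesssim2^{\eta n}\mathcal B,$$
where $g_n$ depends linearly on $g$ alone. Choose $e$ so that
$$P_uf_{n_0}=P_u(\Sigma_{\lambda_0}w_0+e)=-\sum_{j\ge n_0}A^{n_0-1-j}P_ug_j.$$
By \eqref{dich} the series converges. The vector $e$ is linear in $(w_0,g)$, and $\|e\|_X\lesssim2^{\eta n_0}\mathcal B$. With this choice,
$$f_n=A^{n-n_0}P_sf_{n_0}+\sum_{n_0\le j<n}A^{n-1-j}P_sg_j-\sum_{j\ge n}A^{n-1-j}P_ug_j,$$
so $\|f_n\|_X\lesssim2^{\eta n}\mathcal B$ by \eqref{dich}. Applying \eqref{step} on each intermediate time interval, we obtain $\|w(t)\|_{X_\lambda}\lesssim\lambda^{-\eta}\mathcal B$ for all $t\in[t_0,0)$.

\emph{The $L^2$ norm.} Since $E$ is finite-dimensional, $\|w(t_0)\|_{L^2}\lesssim\lambda_0^{-\eta}\mathcal B$. By \eqref{symbol} and \eqref{hardy},
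$$\|\cV w\|_{L^2}+\|g\|_{L^2}\lesssim\|w\|_{L^2}+\lambda^{-\eta}\|w\|_{X_\lambda}+\|g\|_{L^2}\lesssim\|w\|_{L^2}+\lambda^{-2-\eta}\mathcal B.$$
As $\int_{t_0}^t\lambda(t')^{-2-\eta}\,dt'\lesssim\lambda(t)^{-\eta}$, the $L^2$ energy estimate and Gronwall's inequality give $\|w(t)\|_{L^2}\lesssim\lambda^{-\eta}\mathcal B$. This proves Proposition \ref{linear}. \qed

\end{document}
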